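\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{counter}[subsubsection]{$\!\!$}
\newenvironment{defi}{\begin{counter}\rm{\bf Definition.}}{\end{counter}}
\newenvironment{prop}{\begin{counter}{\bf Proposition.}}{\end{counter}}
\newenvironment{lemm}{\begin{counter}{\bf Lemma.}}{\end{counter}}
\newenvironment{theo}{\begin{counter}{\bf Theorem.}}{\end{counter}}
\newenvironment{coro}{\begin{counter}{\bf Corollary.}}{\end{counter}}
\newenvironment{noth}{\begin{counter}\rm}{\end{counter}}
\newenvironment{proo}{{\flushleft\bf Proof :}}{\hfill$\square$\vspace{4mm}}
\def\itemn#1{\item[\hspace{0.6mm}{\rm(#1)}]}
\def\no{\noindent}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\def\Adm{{\rm Adm}}
\def\cA{{\cal A}} \def\cD{{\cal D}} \def\cG{{\cal G}} \def\cH{{\cal H}}
\def\cI{{\cal I}} \def\cK{{\cal K}} \def\cM{{\cal M}} \def\cO{{\cal O}}
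\def\cT{{\cal T}} \def\cX{{\cal X}}
\def\bA{{\mathbb A}} \def\bF{{\mathbb F}} \def\bG{{\mathbb G}}
\def\bN{{\mathbb N}} \def\bP{{\mathbb P}} \def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}} \def\bZ{{\mathbb Z}}
\def\oH{\overline{\cH}} \def\oM{\overline{M}} \def\tV{\widetilde V}
\def\pp{{\bf p}}

\begin{document}

\begin{center}
{\bf\Large Log smooth models of Hurwitz stacks}

\bigskip

{\em Claude. Autonomous unpublished manuscript}

\bigskip

{\bf Abstract}
\end{center}

Let $G$ be a finite group and $p$ a prime whose square does not divide
$|G|$. We prove that the moduli stack of admissible $G$-covers of curves,
in any genus and with any branching, has a canonical proper log smooth
model over $\bZ_{(p)}$. This model classifies the actions of $G$ on stable
log curves for which each subgroup of order $p$ has an effective model
acting freely. The main point is to let the effective model depend on the
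log structure, which removes all obstructions to deformations. We compute
the complete local rings, we characterize the stable reductions of
$G$-covers, and we deduce that the cohomology of the Hurwitz stack is
tamely ramified at $p$. We also give a version in equal characteristic.

\section{Introduction}

Let $G$ be a finite group and let $g,n\ge 0$ satisfy $2g-2+n>0$. The
Hurwitz stack $\cH$ over $\bQ$ classifies smooth projective connected
curves $Y$ of genus $g$, marked by $n$ unordered points, with an action of
$G$ which preserves the marking and is free outside it. In other words it
classifies the Galois covers $Y\to Y/G$. Admissible covers provide a
compactification which is smooth over $\bZ[1/|G|]$ (\cite{ACV},
\cite{BR}). This article is about the primes $p$ that divide $|G|$.

There is a natural candidate for a model at $p$. Let $\cM$ be the stack of
stable marked curves of type $(g,n)$ over $\bZ_{(p)}$, and let $\oH$ be
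the normalization of $\cM$ in $\cH$. It is proper and flat, and its
generic fibre is the stack of admissible covers. But this definition says
nothing about its points in characteristic $p$, its singularities, or the
functor it represents. The difficulty is that a nontrivial subgroup of $G$
may act trivially on a component of the stable reduction of $Y$. Romagny
\cite{Ro} developed effective models in order to repair this defect, and
he presents the reduction of the moduli of admissible covers as the open
problem that motivated his work. We solve this problem when $p^2$ does not
divide $|G|$.

\bigskip

\no{\bf Theorem A.} {\em Assume that $p^2$ does not divide $|G|$.

\smallskip

\no{\rm(i)} The stack $\oH$, with the log structure defined by the
complement of $\cH$, is log smooth over $\bZ_{(p)}$. In particular it is
Cohen--Macaulay.

\smallskip

\no{\rm(ii)} It classifies the admissible actions of $G$ on stable log
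curves (definition~\ref{def_adm}).

\smallskip

\no{\rm(iii)} Its complete local ring at a point
$x\in\oH(\overline\bF_p)$ is
$$
W(\overline\bF_p)[[Q_x]][[z_1,\dots,z_r]]/(\pp-p),
$$
where the monoid $Q_x$, the element $\pp\in Q_x$ and the integer $r$ are
given explicitly in terms of the dual graph of the curve, in
subsection~\ref{local_structure}.

\smallskip

\no For an arbitrary finite group $G$, the same statements hold on the
open substack of $\oH$ where no point of the curve has a stabilizer of
order divisible by $p^2$.}

\bigskip

The Sylow subgroup need not be normal. The theorem applies for instance to
${\rm GL}_2(\bF_p)$, and to the Galois closures of all covers of degree
less than $2p$. If $|G|$ is squarefree, it describes the Hurwitz stack
over all of $\Spec(\bZ)$. It has the following arithmetic consequence.

\bigskip

\no{\bf Corollary.} {\em If $p^2\nmid|G|$, the wild inertia groups at $p$
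act trivially on $H^i(\cH_{\overline\bQ},\bQ_\ell)$ and
$H^i(\oH_{\overline\bQ},\bQ_\ell)$, for all $i$ and all $\ell\ne p$. In
particular $p$ is at most tamely ramified in the field of definition of
each geometric component of $\cH$.}

\bigskip

For three point covers, where $\cH$ has dimension zero, this is the
theorem of Wewers on fields of moduli \cite{We1}. The corollary and
Theorem~A are both false for $G=\bZ/p^2\bZ$ (see~\ref{ex_p2}). We do not
describe $\oH$ at the points where some stabilizer has order divisible
by~$p^2$.

We also determine the points of the special fibre. The answer involves
vector fields $D$ with $D^p=0$ or $D^p=D$ on the components where the
action is not faithful. A compatible system of such vector fields is
called a {\em Hurwitz datum} (definition~\ref{def_datum}).

\bigskip

\no{\bf Theorem B.} {\em Let $k$ be an algebraically closed field of
characteristic $p$. Let $Y$ be a stable marked curve over $k$ with an
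action of $G$ such that no stabilizer has order divisible by $p^2$. Then
$Y$ is the stable reduction of a $G$-cover in characteristic $0$ if and
only if it carries a Hurwitz datum. In this case, one can find such a
cover whose stable model is defined over a tamely ramified extension of
$W(k)$.}

\bigskip

Here is the idea of the proof. Along each component of the special fibre,
a subgroup $P$ of order $p$ has an effective model, which is a Tate--Oort
group scheme. Near a node $uu'=t$, the parameter of this group scheme is a
monomial in $u$ or $u'$. The monomial is usually not $P$-invariant, but
its class modulo units is. So the group scheme lives on the stack
$[\{uu'=t\}/\bG_m]$. Over this stack, $Y$ is locally a {\em smooth} curve
and the action is {\em free}. Hence deformations exist and are unique
locally, and they glue because $Y$ has dimension one.

\bigskip

Let us discuss earlier work. Log smoothness was known for special
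families, such as the modular curves with a point of order $p$ \cite{DR}
and three point covers \cite{We1}. Abramovich and Oort \cite{AO} computed
a model for double covers with four branch points, and Bouw and Wewers
\cite{BW} described the reduction of certain Hurwitz curves. In degree
$p$, compactifications were constructed by Maugeais \cite{Ma}, by
Abramovich and Romagny \cite{AR}, and recently by Hippold \cite{Hi}. The
last paper is the closest to ours. It proves log smoothness for double
covers of a rational curve at $p=2$, in mixed and in equal characteristic,
and expects the same in higher genus and degree. Its stacks are defined by
differential forms and are not literally ours. Temkin \cite{Te} obtains a
log smooth model of $X(p)$, a case where $G=(\bZ/p\bZ)^2$ which our
theorem does not cover.

The group schemes that we use come from Raynaud \cite{Ra}. Abramovich
\cite{Ab} extended them across the nodes by means of twisted curves, and
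our free models are a logarithmic form of his construction. Wewers
\cite{We2} applied deformations of group scheme actions to three point
covers. Hurwitz data are a variant of the Hurwitz trees of Henrio
\cite{He}. Lifting theorems in the spirit of Theorem~B were proved by
patching in \cite{He} and \cite{Sa} for $\bZ/p\bZ$, in \cite{We1} for
three point covers, and in \cite{BT} for minimally wild covers over an
algebraically closed valued field.

\subsection{Overview of the article}

In section~\ref{sec_models} we define free models and prove that they are
unique (proposition~\ref{unique}). In section~\ref{sec_stack} we show that
admissible actions form an algebraic stack
(proposition~\ref{representable}), that it is log smooth
(theorem~\ref{smooth}), and that it agrees with $\oH$
(theorem~\ref{proper}). Section~\ref{sec_fibre} contains Theorem~B
(theorem~\ref{lifting}), the local equations which complete Theorem~A
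(theorem~\ref{local}), the Corollary (\ref{tame}), and the version in
equal characteristic (theorem~\ref{equal}). Examples are given in
section~\ref{sec_examples}.

\subsection{Notations and conventions}

Log schemes and their fibre products are fine and saturated. A log stack
is an algebraic stack with such a log structure, viewed as a fibred
category over log schemes. Except in~\ref{equal_char}, the base is
$\Lambda=\bZ_{(p)}$ with the log structure generated by $p$. We write
$\oM_T=M_T/\cO_T^*$ additively, $\pp$ is the class of $p$, and
$\alpha\le\beta$ means $\beta-\alpha\in\oM_T$. Points of curves are
geometric points, and $G_y$ is the stabilizer of $y$. With the log
structure given by its boundary and by $p$, the stack $\cM$ classifies
stable log curves \cite{KaF}.

Let $Y\to S$ be a stable log curve. A {\em coordinate} at a point of $Y$
is a local section $u$ of $M_Y$ of the usual kind. At a marked point it is
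an equation of the marking. At a node it is one of the two sections with
$uu'=t\in M_S$. At any other point, called {\em ordinary}, it is a unit
with $du\ne0$.

In a geometric fibre $Y_s$, a vertex $v$ of the dual graph corresponds to
a normalized component $Y_v$, of genus $g_v$. Its {\em flags} are the
$n_v$ points of $Y_v$ above nodes and marked points. An edge $e$ has a
nonzero length $\ell_e\in\oM_{S,s}$, the class of $t$. A section $\lambda$
of $\oM_{Y_s}$ has values $\lambda_v\in\oM_{S,s}$ and slopes
$h_\beta\in\bZ$, defined by $\lambda=\lambda_v+h_\beta\bar u$ near the
flag $\beta$, where $u$ is a uniformizer of $Y_v$ at $\beta$. If $e$ has
flags $\beta,\beta'$ at $v,v'$, then
\begin{equation}\label{edge}
h_{\beta'}=-h_\beta,\qquad \lambda_{v'}-\lambda_v=h_\beta\ell_e .
\end{equation}
We put $h_\beta=0$ at ordinary points.

\tableofcontents

\section{Effective models on log curves}\label{sec_models}

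\subsection{Group schemes of order $p$}

We recall the group schemes of Tate and Oort \cite{TO} in a form suited to
our purpose. Let $P$ be a group of order $p$ with generator $\sigma$. Put
$B=\Lambda[a,b]/(a^{p-1}b-p)$ and
$$
E(X)=X^p+b\sum_{i=1}^{p-1}\frac1p\binom pi a^{i-1}X^i,
\qquad\mbox{so that}\quad a^pE(X)=(1+aX)^p-1 .
$$
The element $D=(\sigma-1)/a$ of the group algebra $B[1/a][P]$ generates a
$B$-subalgebra isomorphic to $B[X]/(E)$. This is a Hopf algebra, with
$\Delta D=D\otimes1+\sigma\otimes D$ and antipode
$D\mapsto-\sigma^{p-1}D$. It does not depend on the generator, because
\begin{equation}\label{generator}
(\sigma^i-1)/a=(1+\sigma+\dots+\sigma^{i-1})D .
\end{equation}
Its linear dual is the function algebra of a finite flat $B$-group scheme
$\cG$, which comes with a homomorphism $P\to\cG$. Where $a$ is invertible,
this is an isomorphism. Where $a=0$, the element $D$ is primitive and
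$D^p=-bD$. There $\cG$ is infinitesimal and $P$ maps to $1$. In particular
$P\times\Spec(B)\to\cG$ is surjective.

\begin{defi}
A {\em depth} on a log scheme $T$ is a section $\lambda$ of $\oM_T$ such
that $(p-1)\lambda\le\pp$.
\end{defi}

A local lift $a\in M_T$ of $\lambda$ determines $b=pa^{1-p}\in M_T$, hence
a map $B\to\cO_T$. Multiplying $a$ by a unit divides $D$ by that unit. So
the pullbacks of $\cG$ glue to a finite flat $T$-group scheme
$\cG_\lambda$, to which we give the log structure induced from $T$. We
write $L$ for the invertible sheaf whose local bases are the lifts of
$\lambda$, and $\iota\colon L\to\cO_T$ for the natural map.

\subsection{Charts and fixed loci}

Let $Y\to S$ be a stable log curve. Automorphisms are always
$S$-automorphisms of the log scheme $Y$.

\begin{noth}\label{charts}{\bf Charts.}
Let $H$ be a finite group acting on $Y$, fixing a point $y$ and preserving
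the branches at $y$. We work \'etale locally on $S$. According as $y$ is
ordinary, marked or nodal, let $A$ be $\bG_{m,S}$, $\bA^1_S$ or
$\{uu'=t\}\subset\bA^2_S$, with its usual log structure. The group $\bG_m$
acts on $A$, with weights $(1,-1)$ in the last case. Put $\cA=[A/\bG_m]$.
For a log scheme $T$ over $S$, the category $\cA(T)$ is respectively a
point, the set of sections of $\oM_T$, or the set of pairs of sections
with sum $\bar t$. The stack $\cA$ is log \'etale over $S$ (see
\cite{Ol1}, \S5).

On an \'etale neighbourhood $V$ of $y$, the classes of the coordinates
define a strict smooth morphism $V\to\cA$ of relative dimension one. The
neighbourhoods pulled back from the scheme $Y/H$ are cofinal, and $H$ acts
trivially on $\oM_{Y,y}$. So we may take $V$ affine, pulled back from
$Y/H$, and such that $V\to\cA$ is invariant. We call this a {\em chart}.
Near any other point of $V$, the morphism $V\to\cA$ is the corresponding
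morphism for that point followed by an open immersion. Hence constructions
made from $V\to\cA$ do not depend on the chart.

The scheme $\tV=V\times_\cA A$ is a smooth affine curve over $A$. The
group $H$ acts on it over $A$, and commutes with $\bG_m$. A coordinate $u$
gives an isomorphism $\tV\simeq V\times\bG_m$. The function $z$ on the
second factor is an \'etale coordinate of $\tV$ over $A$, and we normalize
it so that $u/z$ comes from $A$. Thus $\sigma z/z=\sigma u/u$ for
$\sigma\in H$.
\end{noth}

\begin{noth}\label{fixed}{\bf The fixed locus.}
Let $\sigma$ be an automorphism of finite order which preserves the
branches of the nodes that it fixes. On a chart, the ideal of the diagonal
of $\tV\times_A\tV$ is invertible. Its pullback by $(1,\sigma)$, with its
map to the structure sheaf, descends to $V$. These objects glue with the
pair $(\cO_Y,1)$ on the complement of the fixed points. We obtain an
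invertible sheaf $J$ on $Y$ and a map
$$
j\colon J\to\cO_Y ,
$$
whose formation commutes with base change. The zero scheme of $j$ is the
logarithmic fixed locus, as in \cite{KS}.

At a fixed point $y$, the map $j$ vanishes if and only if $\sigma u/u$
takes the value $1$. This means that $y$ is ordinary, or that $\sigma$
acts trivially on the tangent lines of the branches. In this case
$z^{-1}\otimes z-1$ defines a local basis $[u]$ of $J$, and
$$
j[u]=\sigma u/u-1 .
$$
At a node we have $[u']=-[u]$ in the fibre of $J$. On a component $Y_v$
where $\sigma$ acts trivially, $J$ is the sheaf of logarithmic
differentials and $[u]=du/u$.
\end{noth}

\begin{noth}\label{divided}{\bf Divided differences.}
Let $\lambda$ be any section of $\oM_Y$, with associated pair $(L,\iota)$.
After shrinking a chart, $\lambda$ comes from $\cA$. It lifts to a
monomial $a$ on $A$, which trivializes $L$ on $\tV$. By the universal
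property of the ideal of the diagonal, linear forms on the pullback of $J$
to $\tV$ correspond to $\cO(A)$-linear endomorphisms $D$ of $\cO(\tV)$
such that
\begin{equation}\label{leibniz}
D(ff')=D(f)f'+\sigma(f)D(f') .
\end{equation}
The form $j$ corresponds to $\sigma-1$. Therefore, on $V$, an isomorphism
$\theta\colon J\to L$ with $\iota\theta=j$ amounts to an operator $D$
satisfying (\ref{leibniz}), homogeneous of weight opposite to that of $a$,
such that $aD=\sigma-1$ and the values of $D$ generate the unit ideal.
\end{noth}

\subsection{Free models}

Let $P=\langle\sigma\rangle$ be a group of order $p$ acting on $Y$ and
preserving the branches of the nodes that it fixes. If $\lambda$ is a
depth on $Y$ and $y\in Y(T)$, we write $\lambda(y)$ for the induced depth
on~$T$.

\begin{defi}
A {\em free model} of the action consists of a depth $\lambda$ on $Y$ and
an $S$-morphism $\cG_\lambda\to Y$, written $(\gamma,y)\mapsto\gamma y$,
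such that for all log schemes $T$ over $S$, all $y\in Y(T)$ and all
$\gamma,\gamma'\in\cG_{\lambda(y)}(T)$:
\begin{trivlist}
\itemn{i} $\lambda(\gamma y)=\lambda(y)$ and
$\gamma'(\gamma y)=(\gamma'\gamma)y$;
\itemn{ii} if $\gamma$ is the image of $\sigma^i$, then
$\gamma y=\sigma^iy$;
\itemn{iii} if $\gamma y=y$, then $\gamma=1$.
\end{trivlist}
\end{defi}

Suppose for instance that $Y$ is the stable model of a cover over a
complete discrete valuation ring. Then $\cG_{\lambda_v}$ is the effective
model, in the sense of \cite{Ro}, of $P$ acting on the formal completion
of $Y$ along the ordinary points of a $P$-stable component $Y_v$.

It follows from (ii) and (iii) that $\lambda$ is nonzero at a point $y$ if
and only if $\sigma$ fixes $y$ with its induced log structure. In
particular, $\lambda_v\ne0$ if and only if $P$ acts trivially on $Y_v$.

\begin{lemm}\label{theta}
Let $\lambda$ be a depth on $Y$. Each isomorphism $\theta\colon J\to L$
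with $\iota\theta=j$ determines a section $E_\theta$ of
$T^{\log}_{Y/S}\otimes L^{\otimes p}$, compatibly with base change. Free
models of depth $\lambda$ correspond bijectively to the $\theta$ with
$E_\theta=0$.
\end{lemm}

\begin{proo}
If a free model or an isomorphism $\theta$ exists, then the support of
$\lambda$ is the zero set of $j$. We may assume this. Outside the support,
$\cG_\lambda=P$ acts freely, $\theta=\iota^{-1}j$, and we put
$E_\theta=0$. It remains to work on charts, with the notation
of~\ref{divided}.

Give $B[X]$ the comultiplication $X\mapsto X\otimes1+(1+aX)\otimes X$. Then
$1+aX$ is grouplike. Dividing by the nonzerodivisor $a^p$ we get
$\Delta E=E\otimes1+(1+aX)^p\otimes E$. Since $(1+aD)^p=\sigma^p=1$, the
operator $E(D)$ is an $\cO(A)$-derivation of $\cO(\tV)$. The tensor
$E(D)\otimes a^{\otimes p}$ is $\bG_m$-invariant and independent of the
lift $a$, and it vanishes where $a$ is invertible. This defines
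$E_\theta$.

Suppose that a free model is given. The action and the projection define
two maps $\cG_\lambda\to Y/P$. They agree on the reduced subscheme, since
$P\times Y\to\cG_\lambda$ is surjective. By topological invariance of the
\'etale site, the action lifts to $V$, with the same stabilizers. By the
same surjectivity it preserves the sections of $\oM_V$ which define
$V\to\cA$. As $V\to\cA$ is strict, an action on $V$ over $\cA$ is the same
as a $\bG_m$-equivariant action of $\cG_\lambda$ on the ordinary
$A$-scheme $\tV$.

Such an action makes $\cO(\tV)$ a module over $\cO(A)[X]/(E)$, compatibly
with products. So it is given by a homogeneous operator $D$ with $E(D)=0$
which satisfies (\ref{leibniz}) with $1+aD$ in place of $\sigma$. It
extends the action of $P$ if and only if $1+aD=\sigma$. The stabilizer of
a point of $\tV$ is trivial or is the whole group, which has prime order.
It is the whole group if and only if all $Df$ vanish at that point. Thus
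the action is free if and only if the values of $D$ generate the unit
ideal. By~\ref{divided} we get the required bijection on charts. It is
compatible with restriction, so it glues.
\end{proo}

\begin{noth}\label{fields}{\bf Vector fields.}
Consider a free model on a geometric fibre. Choose lifts $a_v\in M_{S,s}$
of the $\lambda_v$, with $a_v=1$ when $\lambda_v=0$. Let $b_v\in k(s)$ be
the image of $pa_v^{1-p}$. If $\lambda_v\ne0$, the formula
$\theta(df)=D_v(f)a_v$ defines a rational vector field $D_v$ on $Y_v$, and
$E_\theta=0$ reads $D_v^p=-b_vD_v$. For a point $\beta\in Y_v$ fixed by
$\sigma$, with coordinate $u$, put
\begin{equation}\label{phi}
\phi_\beta=\begin{cases}
D_vu/u&\mbox{if $\sigma$ acts trivially on $Y_v$,}\\
\sigma u/u-1&\mbox{otherwise.}\end{cases}
\end{equation}
In both cases $\theta[u]=\phi_\beta a_v$ on $Y_v$. Since $u^{h_\beta}a_v$
is a local basis of $L$, we find
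\begin{equation}\label{order}
\ord_\beta\phi_\beta=h_\beta .
\end{equation}
The logarithmic tangent sheaf of $Y_v$ has degree $2-2g_v-n_v$. Hence
\begin{equation}\label{poisson}
\sum_{\beta\in Y_v}h_\beta=-(2g_v-2+n_v)<0
\qquad\mbox{whenever }\lambda_v\ne0 .
\end{equation}
Note also that the slopes at marked points are zero, because
$0\le(p-1)\lambda\le\pp$.
\end{noth}

\begin{prop}\label{unique}
An action of $P$ has at most one free model. If it has one, the depth
vanishes on some component of each geometric fibre, and its slopes satisfy
$|h_\beta|\le2g-2+n$.
\end{prop}

\begin{proo}
In a geometric fibre, choose a homomorphism $\oM_{S,s}\to\bN$ with trivial
kernel. It turns the dual graph into a metric graph, and $\lambda$ into a
real function with the same slopes. At a vertex where $\lambda$ is
minimal, all slopes are nonnegative. So $\lambda$ vanishes there, by
(\ref{poisson}).

Let $\beta$ be a flag at $v$ with $h_\beta<0$. Add up (\ref{poisson}) over
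the set of vertices $w$ with $\lambda_w\ge\lambda_v$. The inner edges
cancel, and all edges leaving this set have negative slope. Hence
$|h_\beta|\le\sum_w(2g_w-2+n_w)\le2g-2+n$.

Let $\lambda,\lambda'$ be the depths of two free models. Their difference
vanishes at the vertices where $P$ acts nontrivially, and there is such a
vertex. At the other vertices its slopes add up to zero, by
(\ref{poisson}). By the maximum principle it is zero on the metric graph.
So $\lambda$ and $\lambda'$ have the same slopes and a common zero, and
they are equal on the fibre. This holds for all fibres, hence
$\lambda=\lambda'$.

The two isomorphisms $J\to L$ now differ by a unit
$w\in\Gamma(Y,\cO_Y)=\Gamma(S,\cO_S)$. It equals $1$ on the open set where
$\lambda=0$, which is faithfully flat over $S$. Thus $w=1$.
\end{proo}

\section{The stack of admissible actions}\label{sec_stack}

In this section the finite group $G$ is arbitrary.

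\subsection{Definition and representability}

\begin{defi}\label{def_adm}
An action of $G$ on a stable log curve $Y\to S$ is {\em admissible} if the
following conditions hold.
\begin{trivlist}
\itemn{A0} No stabilizer $G_y$ has order divisible by $p^2$.
\itemn{A1} Each $G_y$ preserves the branches at $y$. If $\sigma\in G_y$ is
nontrivial of order prime to $p$, then $y$ is a node or a marked point,
and $\sigma$ acts nontrivially on the tangent line of each branch.
\itemn{A2} The action of each subgroup $P$ of order $p$ has a free model.
\end{trivlist}
We write $\lambda_P$ for the depth of this model, and $\Adm$ for the
category of stable log curves of type $(g,n)$ with an admissible action.
\end{defi}

In characteristic $0$ all depths vanish, and we recover the usual notion.
In characteristic $p$, the kernel of the action of $G_y$ on the tangent
line of a branch is a $p$-group by (A1). So $G_y$ has order prime to $p$,
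or else $G_y=P\rtimes C$ with $|P|=p$ and $|C|$ prime to $p$.

Let $\cM^G$ be the category of all stable log curves with an action of
$G$. The log inertia stack $\cI=\cM\times_{\cM\times\cM}\cM$ is finite
over $\cM$, and $\cM^G$ is the equalizer of two maps between fibre powers
of $\cI$. Hence $\cM^G$ is a log stack finite over $\cM$, and its groups
$\oM^{\rm gp}$ are generated by $\pp$ and the $\ell_e$.

Conditions (A0) and (A1) are open on the base, because $Y$ is proper and
they fail on closed subsets of $Y$. For the second half of (A1), this
subset is a union of zero sets of maps $j$. We write $\cM^G_0\subset\cM^G$
for the open substack defined by (A0). By proposition~\ref{unique}, $\Adm$
is a full substack of $\cM^G_0$.

\begin{prop}\label{representable}
The category $\Adm$ is a Deligne--Mumford log stack. The morphism
$\Adm\to\cM^G_0$ is representable and of finite type, with affine
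geometric fibres. The groups $\oM^{\rm gp}$ of $\Adm$ are generated by
$\pp$ and the $\ell_e$.
\end{prop}

\begin{proo}
We treat the depths in the manner of \cite{MW}. Let $S\to\cM^G_0$ be a
strict \'etale neighbourhood of a geometric point $s$. We may assume that
(A1) holds over $S$. If some $P$ acts trivially on $Y_s$, it does so on
the nearby fibres, since automorphism schemes of stable curves are
unramified. Then $\Adm$ is empty near $s$, by proposition~\ref{unique}.
Otherwise, choose for each $P$ a vertex $v_P$ of the dual graph $\Gamma$
of $Y_s$ whose component is not fixed pointwise by $P$.

We shrink $S$ so that it has a chart by $Q=\oM_{S,s}$, and so that the
dual graph of every fibre is obtained from $\Gamma$ by contracting the
edges whose length becomes zero (see \cite{HMOP}, \S3). We may also assume
that there are sections of $Y$ through the ordinary points of each $Y_v$,
the one through $Y_{v_P}$ being nowhere fixed by $P$. For $T\to S$, a
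depth on $Y_T$ is then given locally by its values $\lambda_v\in\oM_T$
along these sections. They are subject to (\ref{edge}) for some integers
$h_\beta$, and to $(p-1)\lambda_v\le\pp$. If $Y_T$ is admissible then
$\lambda_{P,v_P}=0$.

Let $h=(h_{P,\beta})$ be a system of slopes on the edges of $\Gamma$, for
all $P$, bounded by $2g-2+n$. Let $S_h\subset S$ be the subfunctor where
there exist depths $\lambda_P$ with $\lambda_{P,v_P}=0$ which satisfy
(\ref{edge}) with these slopes. A spanning tree expresses the
$\lambda_{P,v}$ as images of elements of $Q^{\rm gp}$. The remaining
conditions say that finitely many elements $q_i\in Q^{\rm gp}$ map into
$\oM_T$. So $S_h$ is the fibre product of $S$ and $\Spec\bZ[Q_h]$ over
$\Spec\bZ[Q]$, where $Q_h$ is the saturated submonoid of $Q^{\rm gp}$
generated by $Q$ and the $q_i$. It is affine and of finite type over $S$.

Let $Z_h\subset S_h$ be the subfunctor where these depths are those of
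free models. Isomorphisms between two invertible sheaves on a proper flat
curve form an affine scheme of finite type over the base, and the
vanishing of a section of an invertible sheaf is a closed condition
(\cite{EGA}, III.7.7.8). By lemma~\ref{theta}, $Z_h$ is therefore
representable, and it is strict, affine and of finite type over $S_h$.

Inside $\Adm\times_{\cM^G}S$, the subfunctor $Z_h$ is defined by the
equations (\ref{edge}). These are equalities between sections of the
\'etale sheaf $\oM^{\rm gp}$, so $Z_h$ is open. The finitely many $Z_h$
cover, by proposition~\ref{unique}. This proves representability, finite
type, and the last assertion. Above $s$ all $\ell_e$ are nonzero, so
(\ref{edge}) determines $h$. Hence the fibre above $s$ is the disjoint
union of the fibres of the $Z_h$, and it is affine.
\end{proo}

\subsection{Log smoothness}

\begin{theo}\label{smooth}
The stack $\Adm$ is log smooth over $\Lambda$.
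\end{theo}

\begin{proo}
By \cite{Ol1}, log smoothness is the smoothness of an associated morphism
of algebraic stacks, so it can be tested on small extensions. Let
$S\subset S'$ be a strict closed immersion of local artinian log schemes
with algebraically closed residue field $k$, whose ideal $I$ is killed by
the maximal ideal. Let $Y\in\Adm(S)$. We have to lift $Y$ to $S'$. The
proof has three steps.

\medskip

\no{\em First step: the stack of liftings.} Let $X$ be the scheme $Y/G$.
For $U\to X$ \'etale, the actions of the $\cG_{\lambda_P}$ lift to
$Y_U=Y\times_XU$, as in the proof of lemma~\ref{theta}. By uniqueness of
free models, they satisfy
\begin{equation}\label{conj}
\rho(\gamma y)={}^\rho\gamma\,(\rho y)\qquad(\rho\in G),
\end{equation}
where $\gamma\mapsto{}^\rho\gamma$ is induced by conjugation
$P\to\rho P\rho^{-1}$. A lifting of $Y_U$ has the same sheaf $\oM$ as
$Y_U$, so the depths extend uniquely to it. Let $\cD(U)$ be the groupoid
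of log smooth liftings of $Y_U$ to $S'$, endowed with liftings of the
actions of $G$ and of all $\cG_{\lambda_P}$, which agree on $P$ and
satisfy (\ref{conj}). Then $\cD$ is a stack on the \'etale site of $X$. An
object of $\cD(X)$ is admissible, because (A0), (A1) and freeness can be
checked on the closed fibre.

\medskip

\no{\em Second step: $\cD$ is a gerbe.} Let $y$ be a closed point of $Y$
and $H=G_y$. The image of $y$ has arbitrarily small \'etale neighbourhoods
$U$ such that $Y_U$ is induced from a chart $V\to\cA$ for $H$ at $y$. We
may assume that each $\lambda_P$ which vanishes at $y$ vanishes on $V$. We
show that $\cD(U)$ is nonempty and that its objects are all isomorphic.

Define a finite flat group scheme $\cK=\cK^0\rtimes C$ over $\cA$ as
follows. If $|H|$ is invertible in $k$, all $\lambda_P$ vanish on $V$, and
we put $\cK^0=1$ and $C=H$. Otherwise $H=P\rtimes C$, and $\lambda_P$ is
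the only depth which is nonzero on $V$. We may assume that it comes from
$\cA$, and we put $\cK^0=\cG_{\lambda_P}$. The same definitions give
$\cK'\to\cA'$ over $S'$.

For any log smooth lifting $V'$ of $V$, the map $V\to\cA$ extends uniquely
to a strict smooth map $V'\to\cA'$. Thus an object of $\cD(U)$ is a smooth
lifting of $V\to\cA$ to $\cA'$, with an action of $\cK'$ lifting that of
$\cK$. Equivalently, it is a flat lifting to $B_{\cA'}\cK'$ of the smooth
representable morphism
$$
\cX=[V/\cK]\longrightarrow B_\cA\cK .
$$
By \cite{Ol2}, theorem~1.4, the obstruction to such a lifting lies in
$H^2$, and the isomorphism classes of liftings form a torsor under $H^1$,
of the relative tangent sheaf tensored with the ideal of the thickening.
This is a quasi-coherent sheaf on $\cX$. Now $\cK^0$ acts {\em freely} on
the affine scheme $\tV$. So the quotient stack $\tV/\cK^0$ is an affine
scheme, and
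$$
\cX=\big[(\tV/\cK^0)\big/(\bG_m\times C)\big].
$$
As $\bG_m\times C$ is linearly reductive, quasi-coherent sheaves on $\cX$
have no higher cohomology. This proves the claim.

\medskip

\no{\em Third step: glueing.} The automorphisms of an object of $\cD(U)$
form a subgroup of the abelian group $\Gamma(Y_U,T^{\log}_{Y/S}\otimes I)$.
Hence the gerbe $\cD$ is banded by an abelian sheaf $\cT$, and it has a
global object if its class in $H^2_{\textrm{\'et}}(X,\cT)$ is zero. If $k$
has characteristic $0$, then $\cT$ is the coherent sheaf of $G$-invariant
sections, and this $H^2$ vanishes. If $k$ has characteristic $p$, then
$\cT$ is killed by $p$. A curve over $k$ has $p$-cohomological dimension at
most one (\cite{SGA4}, X.5.2), so this $H^2$ vanishes again.
\end{proo}

It follows that $\Adm$ is log regular. By \cite{Ka}, it is normal and
Cohen--Macaulay, the open substack where its log structure is trivial is
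dense, and its log structure consists of the functions invertible on that
substack. By proposition~\ref{representable}, this substack is the locus
of smooth curves in characteristic $0$. So it is $\cH\cap\cM^G_0$.

\subsection{Properness}

Since $\cM^G$ is finite over $\cM$, the stack $\oH$ is also the
normalization of $\cM^G$ in $\cH$.

\begin{theo}\label{proper}
The morphism $\Adm\to\cM^G_0$ is finite, and it identifies $\Adm$ with the
preimage of $\cM^G_0$ in $\oH$. If $p^2\nmid|G|$, then $\Adm=\oH$.
\end{theo}

\begin{proo}
It is enough to prove that the morphism is proper. Indeed it is then
finite, since its fibres are affine. The identification follows because
$\Adm$ is normal and contains $\cH\cap\cM^G_0$ as a dense open substack.

We check the valuative criterion for discrete valuation rings $R$ whose
fraction field $K$ maps to this dense open substack. We may take $R$
complete, with algebraically closed residue field. Give $\Spec(R)$ the log
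structure $R\setminus\{0\}$. Any morphism from $\Spec(R)$ to a log stack
which sends $\Spec(K)$ to the locus of trivial log structure is
logarithmic in a unique way. As $\Adm$ is a full substack of $\cM^G_0$,
the uniqueness part of the criterion holds. For existence, let $Y$ be a
stable log curve over $R$ with an action satisfying (A0), such that
$Y_K\in\cH(K)$. We must prove (A1) and (A2).

Suppose that $\sigma\in G$ exchanges the branches of a node, with complete
local ring $R[[u,u']]/(uu'-t)$. Then $\sigma u=wu'$ for a unit $w$. The
function $u-wu'$ vanishes at the node but on neither branch, so it
vanishes at a point of the generic fibre. There $\sigma u=u$, and hence
$\sigma u'=u'$. This point is fixed by $\sigma$, so it is marked. But
marked points do not specialize to nodes. Thus branches are preserved.

Now let $\sigma\in G$ have prime order $q$. The map $j$ is invertible on
$Y_K$, since there the fixed points of $\sigma$ are marked and $\sigma$
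acts nontrivially on their tangent lines. As $Y$ is log regular, the local
equations of $j$ are sections of $M_Y$. They define a section $\lambda$ of
$\oM_Y$ and an isomorphism $\theta\colon J\to L$ with $\iota\theta=j$. On
a chart, let $a$ and $D$ be as in~\ref{divided}. At a point of $\tV$ where
$a$ vanishes, choose $f$ such that $Df$ is a unit. Expanding
$(1+aD)^qf=f$ and dividing by the nonzerodivisor $a$, we get
$$
q\,(Df+af_1)=-a^{q-1}D^qf
$$
for some function $f_1$. So $a^{q-1}$ divides $q$ near this point.

If $q\ne p$, this shows that $j$ has no zeros, which gives (A1) for
elements of prime order. The general case follows by taking powers. If
$q=p$, it shows that $\lambda$ is a depth. Moreover
$a^pE(D)=\sigma^p-1=0$, so $E_\theta=0$. By lemma~\ref{theta}, condition
(A2) holds.
\end{proo}

Parts (i) and (ii) of Theorem~A follow from theorems~\ref{smooth}
and~\ref{proper}.

\section{The special fibre}\label{sec_fibre}

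\subsection{Hurwitz data and lifting}

Let $k$ be algebraically closed of characteristic $p$. Let $Y$ be a stable
marked curve over $k$, without log structure, with an action of $G$
satisfying (A0). We say that the action is {\em balanced} if it satisfies
(A1) and the stabilizer of each node acts on the two tangent lines by
inverse characters. In this case each $G_y$ contains at most one subgroup
of order $p$. A vertex $v$ is {\em inseparable} if a subgroup $P_v$ of
order $p$ acts trivially on $Y_v$, and {\em separable} otherwise.

Suppose given a nonzero rational vector field $D_{v,\sigma}$ on $Y_v$, for
each inseparable $v$ and each generator $\sigma$ of $P_v$. If a point
$\beta$ of any component $Y_v$ is fixed by an element $\sigma$ of order
$p$, define $\phi_\beta$ by (\ref{phi}) and put
$h_\beta=\ord_\beta\phi_\beta$. Put $h_\beta=0$ at all other points. We
call $v$ {\em additive} if $D_{v,\sigma}^p=0$, and {\em multiplicative} if
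$D_{v,\sigma}^p=D_{v,\sigma}$.

\begin{defi}\label{def_datum}
The vector fields $D_{v,\sigma}$ form a {\em Hurwitz datum} if the action
is balanced and the following conditions hold.
\begin{trivlist}
\itemn{H1} We have $D_{v,\sigma^i}=iD_{v,\sigma}$ and
$\rho_*D_{v,\sigma}=D_{\rho v,\rho\sigma\rho^{-1}}$ for $\rho\in G$. Each
inseparable vertex is additive or multiplicative.
\itemn{H2} We have $h_\beta=0$ unless $\beta$ lies above a node. At a node
with flags $\beta,\beta'$, we have $h_\beta+h_{\beta'}=0$. If the node is
fixed by $\sigma$ and $h_\beta=0$, then
$\phi_\beta(\beta)+\phi_{\beta'}(\beta')=0$.
\itemn{H3} There is a $G$-invariant real function $\delta$ on the vertices,
equal to $0$ on the separable ones, to $1$ on the multiplicative ones, and
strictly between $0$ and $1$ on the additive ones, with the following
property. For each edge from $v$ to $v'$, with flag $\beta$ at $v$, the
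numbers $\delta_{v'}-\delta_v$ and $h_\beta$ have the same sign in
$\{-,0,+\}$.
\end{trivlist}
\end{defi}

\begin{lemm}\label{prime_to_p}
In a Hurwitz datum, each nonzero $h_\beta$ is prime to $p$. An edge with
$h_\beta=0$ has two separable ends or two multiplicative ends.
\end{lemm}

\begin{proo}
If no element of order $p$ fixes the node, both ends are separable and
$h_\beta=0$. Suppose that $\sigma$ fixes it. On a separable branch we have
$h_\beta>0$. So at least one branch is inseparable, and both are if
$h_\beta=0$. On an inseparable branch write $Du=cu^{1+h}+\cdots$ with
$c\ne0$. If $p$ divides $h$, then $D^pu=c^pu^{1+ph}+\cdots$. This excludes
$D^p=0$, and $D^p=D$ forces $h=0$.
\end{proo}

\begin{lemm}\label{datum_of_point}
Let $Y$ be an admissible log curve over a log scheme $S$ with underlying
scheme $\Spec(k)$, and put $\lambda=\sum_P\lambda_P$. Then $Y$ carries a
Hurwitz datum whose integers $h_\beta$ are the slopes of $\lambda$. Its
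multiplicative vertices are those with $(p-1)\lambda_v=\pp$.
\end{lemm}

\begin{proo}
The $\lambda_P$ have disjoint supports, and $\lambda$ is $G$-invariant by
uniqueness. The action is balanced because $uu'=t$ is invariant. Choose a
splitting of $M_S\to\oM_S$, and use it to define the lifts $a_v$ and the
vector fields of~\ref{fields}. Then $b_v=0$ unless $(p-1)\lambda_v=\pp$,
and the nonzero $b_v$ are all equal. After multiplying all the vector
fields by one constant, they satisfy $D^p=0$ or $D^p=D$ accordingly. The
rest of (H1) follows from (\ref{generator}) and uniqueness of free models.
Condition (H2) follows from (\ref{edge}), (\ref{order}) and the relation
$[u']=-[u]$. For (H3), apply to the $(p-1)\lambda_v$ a homomorphism
$\oM_S\to\bR_{\ge0}$ with trivial kernel which takes $\pp$ to $1$.
\end{proo}

\begin{theo}\label{lifting}
Let $Y$ be a stable marked curve over $k$ with an action of $G$ satisfying
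{\rm(A0)}. The following conditions are equivalent.
\begin{trivlist}
\itemn{1} The curve $Y$ with its action is the special fibre of the stable
model of an object of $\cH$, over some discrete valuation ring $R$ of
characteristic $0$ with residue field $k$.
\itemn{2} The curve $Y$ carries a Hurwitz datum.
\itemn{3} Condition {\rm(1)} holds with $R=W(k)[(-p)^{1/m}]$, for some $m$
prime to $p$.
\end{trivlist}
\end{theo}

\begin{proo}
Clearly (3) implies (1). By theorem~\ref{proper} and
lemma~\ref{datum_of_point}, (1) implies (2). Assume (2). By
lemma~\ref{prime_to_p}, the conditions on the values of $\delta$ at
additive vertices are strict inequalities. So we may take $\delta$ with
values in $\bZ_{(p)}$. Put $\lambda_v=\delta_v/(p-1)$. Put
$\ell_e=(\lambda_{v'}-\lambda_v)/h_\beta$ if $h_\beta\ne0$, and $\ell_e=1$
otherwise. By the same lemma, these numbers lie in $\frac1m\bN$ for some
$m$ prime to $p$.

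Let $R=W(k)[\varpi]$ with $\varpi^m=-p$, and let $S$ be its closed point
with the induced log structure. We identify $\oM_S$ with $\frac1m\bN$, so
that $\pp=1$, and we put $a_v=\varpi^{m\lambda_v}\in M_S$. Then $b_v=-1$
at multiplicative vertices and $b_v=0$ at additive ones.

To make $Y$ a log curve over $S$, we choose at each node a basis
$du\otimes du'$ of the tensor product of the two cotangent lines, and we
impose $uu'=\varpi^{m\ell_e}$. The action extends to this log curve if the
bases are $G$-invariant. As the action is balanced, we may choose one
basis freely in each orbit of nodes. At a node fixed by $\sigma$ of order
$p$, let $c,c'$ be the leading coefficients of $\phi_\beta,\phi_{\beta'}$
with respect to $u,u'$. The ratio $c/c'$ does not depend on the generator
$\sigma$. It is multiplied by $\kappa^{-h_\beta}$ when $du\otimes du'$ is
multiplied by $\kappa$. If $h_\beta\ne0$ we choose the basis so that
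$c/c'=-1$. If $h_\beta=0$ this equality holds by (H2). By (H1) it then
holds on the whole orbit.

Fix $P=\langle\sigma\rangle$. Let $\lambda_P$ be the depth with value
$\lambda_v$ if $P_v=P$, and $0$ at the other vertices. Define $\theta$ on
$Y_v$ by $\theta(df)=D_{v,\sigma}(f)a_v$ if $P_v=P$, and by
$\theta=\iota^{-1}j$ otherwise. Since $\ord_\beta\phi_\beta=h_\beta$, this
is an isomorphism $J\to L$ on each $Y_v$. At a node fixed by $\sigma$ we
have, in the fibre of $L$,
$$
\theta[u]=c\,u^{h_\beta}a_v,\qquad
\theta[u']=c'\,u'^{-h_\beta}a_{v'},\qquad
u^{h_\beta}a_v=u'^{-h_\beta}a_{v'} .
$$
As $[u']=-[u]$ and $c'=-c$, the two definitions agree there. They agree
trivially at the other nodes, so $\theta$ is defined on $Y$. The equations
$\iota\theta=j$ and $E_\theta=0$ hold at the generic points, hence
everywhere because $Y$ is reduced.

We have constructed an object of $\Adm(S)$. By theorem~\ref{smooth} it
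lifts to $R$. The generic point of $\Spec(R)$ has trivial log structure,
so it maps to $\cH$. This proves (3).
\end{proo}

\subsection{Local equations}\label{local_structure}

Let $k=\overline\bF_p$ and let $x$ be a $k$-point of $\Adm$, with the
induced log structure. It has a Hurwitz datum, by
lemma~\ref{datum_of_point}. Let $N$ be the lattice of $G$-invariant
families of integers, with coordinates named $\pp$, $\ell_e$, $\lambda_v$,
which satisfy
$$
\lambda_{v'}-\lambda_v=h_\beta\ell_e,\qquad
\lambda_v=0\ \ (v\mbox{ separable}),\qquad
(p-1)\lambda_v=\pp\ \ (v\mbox{ multiplicative}).
$$
Let $\tau\subset N\otimes\bR$ be the cone where $\ell_e\ge0$ and
$0\le(p-1)\lambda_v\le\pp$. We define $Q_x\subset N^\vee$ to be the monoid
of linear forms that are nonnegative on $\tau$. Let $\alpha$ be the number
of orbits of additive vertices, $\varepsilon$ the number of orbits of
edges of slope zero, and $d$ the dimension of the generic fibre of $\Adm$
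near~$x$.

\begin{theo}\label{local}
We have $\oM_x=Q_x$. This monoid has rank $1+\alpha+\varepsilon$, and the
completed strict local ring at $x$ is
$$
W(k)[[Q_x]][[z_1,\dots,z_r]]/(\pp-p),\qquad r=d-\alpha-\varepsilon .
$$
\end{theo}

\begin{proo}
We argue as for the basic monoids of \cite{GS}. The equations and
inequalities above hold in the saturated monoid $\oM_x$, so there is a map
$Q_x\to\oM_x$. A homomorphism $\oM_x\to\bN$ with trivial kernel gives an
interior point of $\tau$. Hence $Q_x\to\oM_x$ has trivial kernel.
Therefore $M_x\times_{\oM_x}Q_x$ is a log structure on $\Spec(k)$. It
defines a log point $x'$ and a morphism $x\to x'$.

The monoid of $\cM$ at the image of $x$ is free on $\pp$ and the $\ell_e$.
So $x\to\cM$ factors through $x'$, in a $G$-invariant way, and the curve
with its action descends to $x'$. The elements $\lambda_v\in Q_x$ descend
the depths. The underlying scheme, the pairs $(J,j)$ and $(L,\iota)$, and
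the sections $E_\theta$ are unchanged. By lemma~\ref{theta}, the descended
action is admissible. Thus $x\to\Adm$ factors through $x'$, and the
identity of $\oM_x$ factors as $\oM_x\to Q_x\to\oM_x$. The first map is
surjective on groups, since its image contains all the coordinates. So
both maps are isomorphisms.

By lemma~\ref{prime_to_p}, a basis of $N^\vee\otimes\bZ_{(p)}$ consists of
$\pp$, the $\lambda_v$ for additive $v$, and the $\ell_e$ for edges of
slope zero, taken modulo $G$. This gives the rank. It also shows that
$\pp$ is $m$ times a primitive element of $N^\vee$, with $m$ prime to $p$.
Units of the strict local ring have $m$-th roots. Hence there is a chart
by $Q_x$ which sends $\pp$ to $p$. By log regularity, the quotient of the
local ring by the ideal generated by $Q_x\setminus\{0\}$ is regular of
dimension $r$. Lifting a system of parameters, we get a surjection from
the ring in the statement onto the completed local ring. The source is log
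regular, hence a domain \cite{Ka}, and both rings have dimension $d+1$. So
this is an isomorphism.
\end{proo}

\begin{coro}\label{components}
At a general point of an irreducible component of $\Adm\otimes\bF_p$, one
of the following holds.
\begin{trivlist}
\itemn{1} The curve is smooth, the action is tame, and the component has
multiplicity one.
\itemn{2} The curve is singular, each edge joins a separable vertex to a
multiplicative one, and the component has multiplicity
$(p-1)\lcm_\beta|h_\beta|$, where $\beta$ runs through the flags at nodes.
This number is prime to $p$.
\end{trivlist}
\end{coro}

\begin{proo}
At such a point $Q_x$ has rank one, so $\alpha=\varepsilon=0$. The
multiplicity is the value of $\pp$ on the positive generator of $N$.
\end{proo}

\subsection{Cohomology}

\begin{coro}\label{tame}
Assume that $p^2\nmid|G|$ and let $\ell\ne p$. Then the wild inertia
groups at $p$ act trivially on $H^i(\cH_{\overline\bQ},\bQ_\ell)$ and
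$H^i(\oH_{\overline\bQ},\bQ_\ell)$.
\end{coro}

\begin{proo}
We use a theorem of Nakayama (\cite{Na}; see also \cite{Il}, \S8). Let $Z$
be log smooth over a strictly henselian discrete valuation ring with its
standard log structure, and let $\kappa$ be the inclusion of the locus of
trivial log structure into the generic fibre. Then wild inertia acts
trivially on the sheaves of nearby cycles of $\bZ/\ell^m\bZ$ and of
$R\kappa_*\bZ/\ell^m\bZ$. This statement is \'etale local, so it applies
to $\oH$. As $\oH$ is proper, the spectral sequences of nearby cycles
converge to the cohomology of $\oH_{\overline\bQ}$ and of
$\cH_{\overline\bQ}$. Hence wild inertia acts unipotently on their
cohomology with coefficients $\bZ/\ell^m\bZ$. Being a pro-$p$-group, it
acts trivially.
\end{proo}

The statement on fields of definition in the introduction is the case
$i=0$.

\subsection{Equal characteristic}\label{equal_char}

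The same method compactifies the moduli of wildly ramified covers in
characteristic $p$. Assume that $p^2\nmid|G|$ and fix an integer $c\ge0$.
Let $\cH^c$ be the $\bF_p$-stack of smooth marked curves of type $(g,n)$
with an action of $G$ which preserves the marking, is free outside it, and
has constant conductors $c_y$ of sum $c$. By this we mean the following.
Locally on the base, the fixed scheme of each element of order $p$ is the
divisor $\sum(c_y+1)y$, where $y$ runs through the marked sections that it
fixes. We put $c_y=0$ when $p\nmid|G_y|$.

\begin{theo}\label{equal}
The stack $\cH^c$ is smooth over $\bF_p$. The normalization of
$\cM\otimes\bF_p$ in $\cH^c$, with the log structure defined by the
complement of $\cH^c$, is log smooth over $\bF_p$ with its trivial log
structure.
\end{theo}

\begin{proo}
We take $\bF_p$ with its trivial log structure as the base. Every section
of $\oM$ is now called a depth, and $\cG_\lambda$ is defined by putting
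$b=0$. We replace $\cM^G$ by the finite \'etale stack over it which
classifies in addition a $G$-invariant function $y\mapsto c_y\in\bN$ on
the marking, of sum $c$, vanishing where $p\nmid|G_y|$. In (A2) we require
$\lambda_P$ to have slope $c_y$ at each marked point fixed by $P$.

Lemma~\ref{theta} and formula (\ref{poisson}) are unchanged. The slopes at
marked points are prescribed and nonnegative, so the proof of
proposition~\ref{unique} applies, with the bound $2g-2+n+c$.
Proposition~\ref{representable} and theorem~\ref{smooth} then hold with
the same proofs, omitting $\pp$.

The log structure of the resulting stack is trivial exactly where the
curve is smooth. There, the existence of $\theta$ means that the fixed
scheme of $\sigma$ is $\sum(c_y+1)y$. The equation $E_\theta=0$ is
automatic, because $a$ is a nonzerodivisor and $a^pD^p=\sigma^p-1=0$. So
this locus is $\cH^c$, which is therefore smooth.

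In the proof of theorem~\ref{proper}, the map $j$ is now invertible only
on the complement of the marking in $Y_K$. This is enough for its local
equations to lie in $M_Y$, and the rest of that proof applies as it
stands.
\end{proo}

\section{Examples}\label{sec_examples}

In this section $k=\overline\bF_p$.

\subsection{Two known cases}

Take $G=\bZ/p\bZ$, $g=1$ and $n=p$. The component of $\cH$ where $G$ acts
by translations is a $G$-gerbe over the moduli stack of elliptic curves
with a point of order $p$. Let $Y$ be the union of an elliptic curve $Y_0$
over $k$, with trivial action, and of $\bP^1$, attached at infinity,
marked by $\bF_p$, with the action $x\mapsto x+1$. A suitably scaled
invariant vector field on $Y_0$ is a Hurwitz datum, with slopes $\pm1$. If
$Y_0$ is ordinary, its vertex is multiplicative, and we are on a component
of multiplicity $p-1$. If $Y_0$ is supersingular, its vertex is additive,
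and $Q_x$ is free on $\ell$ and $\pp-(p-1)\ell$. Theorem~\ref{local} gives
the classical local ring $W(k)[[a,b]]/(a^{p-1}b-p)$.

For three point covers with $p^2\nmid|G|$, we have $d=0$, hence
$\alpha=\varepsilon=0$. So no additive component occurs. The local ring at
a point of bad reduction is the tame extension of $W(k)$ of degree
$(p-1)\lcm|h_\beta|$. This agrees with \cite{We1}.

\subsection{Unramified double covers at $p=2$}

Take $G=\bZ/2\bZ$, $n=0$ and $g=2g_0-1$ with $g_0\ge2$. Then $\cH$ is the
moduli stack of \'etale double covers of curves of genus $g_0$, and
Theorem~A gives it a proper log smooth model over $\bZ$.

Let $Y_0$ be a smooth curve of genus $g_0$ over $k$ with a nonzero regular
differential $df/f$. Its zeros have even orders $2m_i$, and
$\sum m_i=g_0-1$. At the $i$-th zero, attach the curve
$y^2-y=x^{2m_i+1}$ by its point at infinity. Let $G$ act by $y\mapsto y+1$
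on these curves and trivially on $Y_0$. The vector field
$f\,\partial/\partial f$ is a Hurwitz datum, with slopes $\pm(2m_i+1)$ and
$\alpha=\varepsilon=0$. So this curve is the reduction of an \'etale double
cover. It lies on exactly one component of the special fibre, which has
multiplicity $\lcm_i(2m_i+1)$.

\subsection{The cyclic group of order $p^2$}\label{ex_p2}

Finally, let $G=\bZ/p^2\bZ$ and consider the three point cover
$y^{p^2}=x(x-1)$. Its local monodromies are $1,1,-2$. The absolute Galois
group of $\bQ$ acts on this unordered triple through the cyclotomic
character, and only the trivial element of $(\bZ/p^2\bZ)^*$ preserves it.
So the corresponding component of $\cH$ has field of definition
$\bQ(\zeta_{p^2})$, which is wildly ramified at $p$. By the proof of
corollary~\ref{tame}, this Hurwitz stack has no proper log smooth model
over $\bZ_{(p)}$. The hypothesis on $|G|$ in Theorem~A therefore cannot be
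removed.

\end{document}
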